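\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\bD}{\mathbf D}
\newcommand{\bK}{\mathbf K}
\newcommand{\bV}{\mathbf V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\low}{\mathrm{low}}
\newcommand{\hi}{\mathrm{top}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Non-radial implosion for the defocusing nonlinear Schr\"odinger equation:\\ every smooth profile, in the whole Eulerian range}
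\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth radial self-similar Euler implosion of speed $r>2$ is the blow-up profile of a finite codimension manifold of solutions, without symmetry, of the defocusing nonlinear Schr\"odinger equation with odd power $p$. This holds on $\R^d$, on $\T^d$ and on every closed Riemannian manifold. No repulsivity is assumed, and the codimension is the number of non-decaying modes of the linearized Euler flow. The result applies when $\frac4{p-1}<d-2\sqrt d$, which is exactly the range where such profiles exist.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Historical Background}

Let $M$ be $\R^d$ or a closed connected Riemannian manifold of dimension $d\ge2$, and let $p\ge3$ be odd. We study the equation
\begin{equation}\label{NLS}
i\p_tv+\Delta v-|v|^{p-1}v=0\qquad\text{on }M.
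\end{equation}
Its conserved energy is positive, and its critical Sobolev exponent is $s_c=\frac d2-\frac2{p-1}$. Smooth localized solutions on $\R^d$ are global when $s_c\le1$; see \cite{CKSTT} and the references in \cite{CGSS}. Bourgain \cite{Bou} conjectured the same for $s_c>1$.

Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS2} disproved the conjecture for $(d,p)=(5,9)$, $(6,5)$, $(8,3)$ and $(9,3)$. Their solutions are radial and follow the smooth self-similar implosions of the compressible Euler equations found in \cite{MRRS1}; see also \cite{BCG}. The construction of these profiles needs the non-vanishing of a series, which is checked numerically. The stability analysis needs pointwise inequalities for the profile, known as repulsivity conditions.

The closest work to ours is that of Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS}. For $(d,p)=(8,3)$ they obtain a finite codimension set of non-radial imploding solutions on $\T^8$ and $\R^8$. Their proof uses an additional angular repulsivity condition, which they verify for that pair and for speeds close to the critical one. For the Euler equations themselves, Chen--Cialdea--Shkoller--Vicol \cite{CCSV} and Chen \cite{Chen} avoid repulsivity outside the sonic cone by means of weights. They use that all characteristics are outgoing there, which is false for the short waves of \eqref{NLS}. Cicortas, Rodnianski and Sandine \cite{CRS} proved that the known smooth isentropic Euler implosions do have instabilities.

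A different kind of blow-up, self-similar for the scaling of \eqref{NLS}, was found recently. It is obtained in \cite{BCGS} for radial data and $(d,p)=(3,27),(4,9),(5,7)$, and in \cite{OAI} for an open set of data on $\T^{12}$ and a large power. Those solutions are not in the Eulerian regime considered here.

\subsection{Main result}

We extend the main theorems of \cite{CGSS} in the following ways.
\begin{enumerate}
\item Non-radial finite codimension stability holds for \emph{every} smooth radial profile of speed $r>2$, on every $M$. The data form a Lipschitz manifold in an unweighted Sobolev space, and we identify its codimension (\textbf{Theorem \ref{th:main}}).
\item The pair $(8,3)$ is replaced by all pairs with $\frac4{p-1}<d-2\sqrt d$. No other pair admits such a profile (\textbf{Theorem \ref{th:range}}).
\end{enumerate}

The main idea is to measure regularity with powers of the frequency seen by an observer moving with the fluid, dispersive correction included. This frequency commutes to leading order with the propagation of waves. The sign that is then needed is not repulsivity. It is, essentially, that the Mach number increases with the radius, and we deduce this from the profile equations alone.

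Several ingredients have precedents. The basic energy, weighted by the density and written with its logarithm, is that of \cite{CGSS}; see also \cite{BDD}. Powers of an operator adapted to the sound speed are used in the physical vacuum problem \cite{IT}. Combining high order damping with a linear decay estimate that loses derivatives is familiar from shock stability \cite{MZ}. The selection of the unstable modes by Brouwer's theorem is as in \cite{MRRS2,CGSS}.

\subsection{Setup of the problem}

Put $\ell=\frac4{p-1}$. A \emph{profile of speed $r>2$} is a pair of smooth radial functions $(\Psi,c)$ on $\R^d$ such that, with $U=2\nabla\Psi$ and $V=y+U$,
\begin{gather}
(r-2)\Psi+y\cdot\nabla\Psi+|\nabla\Psi|^2+\frac{c^2}{p-1}=0,\qquad
(r-1)c+V\cdot\nabla c+\frac c\ell\div U=0,\label{prof}\\
c\gtrsim\langle y\rangle^{1-r},\qquad |\nabla^jU|+|\nabla^jc|\les_j\langle y\rangle^{1-r-j}\quad(j\ge0).\label{decay}
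\end{gather}
Here $c$ is the sound speed; the function $S_p$ of \cite{CGSS} is $\ell c/2$. The first equation gives $|\Psi|\les\langle y\rangle^{2-r}$.

Fix $x_0\in M$, normal coordinates $x$ centered at $x_0$, and a small $T>0$. Set
\[
T-t=e^{-rs},\qquad T=e^{-rs_0},\qquad y=e^sx,\qquad h=re^{(2-r)s}.
\]
The condition $r>2$ says that $h\to0$, so that the Euler dynamics dominate. Near $x_0$ we look for solutions
\begin{equation}\label{ansatz}
v=v_E\,e^{w+i\phi/h},\qquad v_E=e^{A_E+i\Psi(y)/h},\qquad e^{(p-1)A_E}=\frac{e^{2(r-1)s}c(y)^2}{(p-1)r^2},
\end{equation}
with $\phi,w$ real and continuous. The linearized Euler flow for $f=(\phi,w)$ is $\p_sf=\mc Lf$, where
\[
\mc Lf=\big(-(r-2)\phi-V\cdot\nabla\phi-c^2w,\ -V\cdot\nabla w-c^{-\ell}\div(c^\ell\nabla\phi)\big).
\]
We let it act on $X_R=H^{2m+1}\times H^{2m}(\{|y|<R\})$, with $m$ and $R$ large. Let $N$ be the number of eigenvalues of $\mc L$ with non-negative real part, counted with algebraic multiplicity. By Proposition \ref{prop:spec}, $N$ is finite and depends only on the profile.

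\begin{theorem}\label{th:main}
Let $p\ge3$ be odd, let $(\Psi,c)$ be any profile of speed $r>2$, and let $x_0\in M$. For every large integer $k$ there is $\delta>0$ such that, for all small $T>0$, there is a non-empty Lipschitz submanifold $\mc M\subset H^{4k+5}(M)$ of real codimension $N$ with the following properties.
\begin{enumerate}
\item[(i)] For $v_0\in\mc M$ the solution of \eqref{NLS} exists on $[0,T)$ and has the form \eqref{ansatz} in a fixed neighborhood of $x_0$. As $t\to T$, for every $R$,
\[
\|(\phi,w)(s)\|_{H^{2k}(|y|<R)}=O(e^{-\delta s}),\qquad \|v(t)\|_{L^\infty}\approx(T-t)^{-\frac{2(r-1)}{r(p-1)}}.
\]
\item[(ii)] The set $\mc M\cap C_c^\infty(M)$ is dense in $\mc M$.
\item[(iii)] There are $R_0,\eps_1>0$ and an open set $\mc O\supset\mc M$ such that $v_0\in\mc O$ lies in $\mc M$ if and only if its solution satisfies $\|(\phi,w)(s)\|_{X_{R_0}}\le\eps_1e^{-\delta(s-s_0)}$ for all $s\ge s_0$.
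\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:range}
Let $p\ge3$ be odd. A profile of speed $r>2$ exists if and only if $\ell<d-2\sqrt d$, that is,
\[
d=5,\ p\ge9;\qquad d\in\{6,7\},\ p\ge5;\qquad\text{or}\qquad d\ge8,\ p\ge3.
\]
For each of these pairs there are profiles, and hence manifolds $\mc M$ as in Theorem \ref{th:main}, for a sequence of speeds increasing to $r^*=\frac{d+\ell}{\sqrt d+\ell}$.
\end{theorem}

\begin{remark}
The data are arbitrary away from $x_0$. Given $v_*\in C_c^\infty(M)$ and a neighborhood of $x_0$, one can arrange that $\mc M$ contains a function equal to $v_*$ outside that neighborhood. In particular the data may vanish or have vortices.
\end{remark}

\begin{remark}
We keep $T$, $x_0$ and the profile fixed, so $N$ includes the modes generated by translations in space and time and by dilation of the profile. We do not compute the value of $N$. No step of the proofs uses a computer.
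\end{remark}

\subsection{Structure of the proof of Theorem \ref{th:main}}

Proposition \ref{prop:mach} shows that every profile satisfies, for some $\kappa\in(0,\frac14)$, the matrix inequalities
\begin{equation}\label{expand}
\nabla V-(V\cdot\nabla\log c)I\ge5\kappa I,\qquad 2\nabla V+(r-2)I\ge5\kappa I\qquad\text{on }\R^d.
\end{equation}
These take the place of repulsivity.

The form \eqref{ansatz} breaks down where $v$ vanishes, so we use an unknown that is logarithmic near $x_0$ and additive far from it. Fix a small $\varrho>0$, and a smooth radially non-increasing $\chi$ equal to $1$ for $|x|\le\varrho$ and supported in $|x|\le2\varrho$. For $v_*\in C_c^\infty(M)$ write
\begin{equation}\label{chart}
v=\mc V(t,x,z):=\chi v_E+(1-\chi)v_*+a\,\frac{e^{\chi z}-1}{\chi},\qquad a=e^{\chi(A_E+i\Psi/h)},\qquad z=w+\frac{i\phi}h.
\end{equation}
The fraction equals $z$ where $\chi=0$. Formula \eqref{chart} agrees with \eqref{ansatz} in the \emph{inner region} $|x|\le\varrho$. We call the rest of $M$ the \emph{outer region}.

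Since $\p_z\mc V=ae^{\chi z}\ne0$, the map $z\mapsto v$ is a local diffeomorphism of $H^j(M)$ for $j>d/2$. It is also injective. Indeed, if $z_1,z_2$ have the same image, then $\chi(z_1-z_2)$ is continuous with values in $2\pi i\mathbb Z$, so it vanishes. The local theory of \eqref{NLS} in $H^{4k+5}$ therefore transfers to $z$, and for $t<T$ the solution continues as long as $z$ is bounded in that space.

\emph{From now on, derivatives and integrals on $M$ refer to its metric multiplied by $e^{2s}$.} Let $\bD$ be the $s$-derivative at a fixed point of $M$, so that $\bD=\p_s+y\cdot\nabla$ in the variables $(s,y)$. Then \eqref{NLS} reads $i\bD v+h\Delta v=re^{-rs}|v|^{p-1}v$, and
\[
i\bD z+h\big(\Delta z+2\nabla\log a\cdot\nabla z+\mc Q(z)\big)=H(s,x,z),\qquad \mc Q(z)=\chi\nabla z\cdot\nabla z+2z\nabla\chi\cdot\nabla z.
\]
Here $H=(re^{-rs}|\mc V|^{p-1}\mc V-i\bD\mc V-h\Delta\mc V)/\p_z\mc V$, with derivatives taken at fixed $z$. Define $\bar c$, $\bar\rho$, $\bar U$, $\mathsf e$ and $G$ by
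\begin{gather*}
\bar c^2=(p-1)hre^{-rs}|a|^{p-1},\qquad\bar\rho=\bar c^{\,\ell},\qquad\bar U=2\nabla(\chi\Psi),\qquad\mathsf e(w)=\frac{e^{(p-1)w}-1}{p-1},\\
H(s,x,z)=H(s,x,0)+h^{-1}\bar c^2\mathsf e(w)+e^{-rs}G(s,x,z).
\end{gather*}
In the inner region $\bar c=c$ and $G=0$. Put $D=\bD+\bar U\cdot\nabla$, $\Delta_\rho=\rho^{-1}\div(\rho\nabla\,\cdot\,)$ and $\mc J\zeta=(-h\Re\zeta,\Im\zeta)$. Taking real and imaginary parts gives
\begin{equation}\label{pert}
\mc Pf:=\big((D+r-2)\phi+\bar c^2w-h^2\Delta_{\bar\rho}w,\ Dw+\Delta_{\bar\rho}\phi\big)=\mc N(f)+\mc E,
\end{equation}
where
\[
\mc N(f)=\mc J\big(-h\mc Q(z)+h^{-1}\bar c^2(\mathsf e(w)-w)+e^{-rs}G(s,x,z)\big),\qquad\mc E=\mc JH(s,x,0).
\]

\subsection{Organization of the paper}

Section \ref{sec:lin} proves the commutator estimate for $\mc P$ and the spectral splitting for $\mc L$. Section \ref{sec:nl} estimates solutions and their differences, and proves Theorem \ref{th:main}. The Appendix proves \eqref{expand} and Theorem \ref{th:range}.

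\subsection{Notation}

Let $\sigma=\frac15\min(r-2,1)$. The local length scale is $\lambda=(1+e^{2s}(\chi|x|^2+1-\chi))^{1/2}$. It equals $\langle y\rangle$ in the inner region, is comparable to $e^s$ in the outer one, and satisfies $\bD\lambda=\lambda-\lambda^{-1}$. We write $F\in\mc S^\alpha$ if $|\nabla^jF|\les_j\lambda^{\alpha-j}$ for all $j$, uniformly for large $s$.

For $f=(\phi,w)$ let $\hat f=(\hat\phi,w)=(\lambda^{r-2}\phi,w)$, and define
\begin{gather*}
[f]_j^2=\int\bar\rho\Big(\sum_{i\le j+1}\lambda^{2(i-j-1)}\big(|\nabla^i\phi|^2+h^2|\nabla^iw|^2\big)+\sum_{i\le j}\lambda^{2(i-j)}\bar c^2|\nabla^iw|^2\Big),\\
\|f\|_{k,\hi}=\sum_{i=0}^{2k}h^i[f]_{2k+i},\qquad
\|f\|_\low=\|\lambda^{-\sigma}\hat f\|_{L^\infty}+\|\lambda^{-\sigma-d/2}\hat f\|_{L^2},\qquad
\|f\|_k=\|f\|_{k,\hi}+\|f\|_\low .
\end{gather*}
For fixed $s$ and large $k$, the norm $\|\cdot\|_k$ is equivalent to that of $H^{4k+1}(M)$.

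Cover $M$, with bounded overlap, by balls $B$ whose radius is a small fixed multiple of the value $\lambda_B$ of $\lambda$ at the center. \emph{Norms on $B$ are always taken after rescaling $B$ to unit size}, so the usual inequalities hold on $B$ with uniform constants. Put $h_B=h\lambda_B^{r-2}$. Then $h_B\les1$, and $h_B\approx1$ in the outer region. Since $\bar c\approx\lambda^{1-r}$, with $2\beta=d-(\ell+2)(r-1)$ we have
\begin{equation}\label{local}
[f]_j^2\approx\sum_B\lambda_B^{2\beta-2j}|f|_{j,B}^2,\qquad
|f|_{j,B}=\|\hat\phi\|_{H^{j+1}(B)}+\|w\|_{H^j(B)}+h_B\|w\|_{H^{j+1}(B)}.
\end{equation}

\section{Linear estimates}\label{sec:lin}

\subsection{The coefficients and the basic energy}

\begin{lemma}\label{lem:coef}
For large $s$ and $k$ the following hold.
\begin{enumerate}
\item[(a)] $\bar c,\bD\bar c,\bar U\in\mc S^{1-r}$, $\chi\in\mc S^0$, and the curvature is in $\mc S^{-2}$.
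\item[(b)] For bounded $z$, all derivatives of $G$ in $(x,z)$, measured in the unscaled metric, are bounded uniformly in $s$.
\item[(c)] $\|\mc E\|_k\les_ke^{-\sigma s}$.
\item[(d)] The symmetric tensor $\bV=I+\nabla\bar U$ satisfies $\bV-D\log\bar c\ge4\kappa$ and $2\bV+r-2\ge4\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{prof} and \eqref{decay}, on $|x|\le2\varrho$ we have $\bD A_E\in\mc S^{-r}$ and $h\bD(\Psi/h)\in\mc S^{2-2r}$. On $\varrho\le|x|\le2\varrho$ it follows that $A_E$, $\Psi/h$ and their first $t$-derivatives are bounded, together with all their $x$-derivatives. This gives (a) and (b). It also shows that, in the outer region,
\[
\hat{\mc E}\in e^{-rs}\mc S^0,\qquad\bV=I+O(e^{-rs}),\qquad D\log\bar c=1-r+O(e^{-rs}).
\]

In the inner region the metric, written in the coordinates $y$, is Euclidean up to an error in $e^{-2s}\mc S^2$. With the Euclidean metric, \eqref{prof} would give $\mc E=(h^2(\Delta A_E+|\nabla A_E|^2),0)$. Hence $\hat{\mc E}\in h\mc S^{-2}+e^{-2s}\mc S^{2-r}$, and the tensors in (d) differ from those in \eqref{expand} by $O(e^{-2s})$. This proves (d).

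Finally, $\mc E$ is supported in a fixed compact set, which meets boundedly many balls $B$ of each dyadic size. So (c) follows from \eqref{local}.
\end{proof}

For $F=(\Phi,W)$ define a Hilbert seminorm by
\[
\|F\|_E^2=\int\bar\rho\big(|\nabla\Phi|^2+\bar c^2W^2+h^2|\nabla W|^2\big)\le[F]_0^2 .
\]
Let $\mc P_1$, $D_1$ and $\|\cdot\|_{E_1}$ be obtained from $\mc P$, $D$ and $\|\cdot\|_E$ by replacing $(\bar\rho,\bar c,\bar U)$ with another triple $(\rho_1,c_1,U_1)$, where $\rho_1,c_1>0$.

\begin{lemma}\label{lem:energy}
We have $\frac d{ds}\|F\|_{E_1}^2\le C_0\|F\|_{E_1}^2+2\langle\mc P_1F,F\rangle_{E_1}$. The constant $C_0$ depends only on $d$, $r$ and a bound for $|\nabla U_1|+|D_1\log\rho_1|+|D_1\log c_1|$.
\end{lemma}

\begin{proof}
Differentiate along the flow of $D_1$. The derivatives of the weights, of $h$, of the metric and of the volume form contribute at most $C_0\|F\|_{E_1}^2$. So does the term $(r-2)\Phi$. With $\Xi=c_1^2W-h^2\Delta_{\rho_1}W$, the remaining terms of $\mc P_1$ contribute a multiple of $\int\rho_1(\nabla\Xi\cdot\nabla\Phi+\Xi\,\Delta_{\rho_1}\Phi)=0$.
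\end{proof}

\subsection{The commutator estimate}

For a small constant $\eps_0>0$ put
\[
L=-\Delta,\qquad\gamma^2=\bar c^2+\eps_0^2,\qquad Q=\gamma^2+h^2L,\qquad K_1=(QL)^k,\qquad K_2=(LQ)^k,
\]
and $\bK f=(K_1\phi,K_2w)$. For $\eps_0=0$, the symbol $\fm=|\xi|^2(\gamma^2+h^2|\xi|^2)$ is the square of the comoving frequency. The constant $\eps_0$ removes its degeneracy where $\bar c$ is small.

We call a quantity \emph{negligible} if, for every $\eta>0$, its modulus is at most $(\eta+C_kh)\|f\|_{k,\hi}^2+C_{k,\eta}\|f\|_\low^2$.

\begin{proposition}\label{prop:comm}
There is $\eps_0>0$ such that, for all large $k$ and $s$,
\begin{gather}
\|\bK f\|_E\les_k\|f\|_{k,\hi}\les_k\|\bK f\|_E+\|f\|_\low,\label{coer}\\
\langle[\mc P,\bK]f,\bK f\rangle_E\le-\kappa k\|\bK f\|_E^2+\text{negligible terms}.\label{comm}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1. Reduction to symbols.} For $j\ge\max(1,\beta+\sigma)$, interpolation on each ball gives
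\begin{equation}\label{lower}
\sum_B\lambda_B^{2\beta-2j}|f|_{j-1,B}^2\le\eta[f]_j^2+C_{j,\eta}\|f\|_\low^2 .
\end{equation}
Let $\mc K^\alpha$ be the class of operators
\[
\sum_{i=0}^kh^{2i}\sum_{j\le2k+2i}A_{ij}\cdot\nabla^j,\qquad A_{ij}\in\mc S^{\alpha+j-2k-2i}.
\]
The principal symbol of such an operator is formed from the terms $j=2k+2i$, for all $i$. Both $K_1$ and $K_2$ belong to $\mc K^0$ and have principal symbol $\fm^k$.

For $P,P'\in\mc K^0$ consider the integrals
\[
\int\bar\rho\,\nabla P\phi\cdot\nabla P'\phi,\qquad\int\bar\rho\bar c^2Pw\,P'w,\qquad h^2\int\bar\rho\,\nabla Pw\cdot\nabla P'w .
\]
Non-principal terms are negligible by \eqref{lower}. In each principal term, integrate by parts until both factors carry the same number of derivatives, moving a factor $h$ with each derivative. By \eqref{lower}, the error is negligible whenever a derivative falls on a coefficient or two derivatives are exchanged. Thus each integral is determined by its principal symbol, up to negligible terms.

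A symbol $h^{2i}A(\xi,\xi)|\xi|^{2j}$ with $A\ge0$ is that of the non-negative form $h^{2i}\int A^{ab}\nabla_a\nabla^j\phi\cdot\nabla_b\nabla^j\phi$. Write $\mathfrak a\preceq\mathfrak b$ if $\mathfrak b-\mathfrak a$ is a sum of such symbols. This relation survives multiplication by $\fm$, by $|\xi|^2$ and by positive weights. It implies the inequality between the corresponding integrals, up to negligible terms.

Since $\gamma\ge\eps_0$, we have $\sum_{i=0}^{2k}h^{2i}|\xi|^{4k+2i}\preceq C_k\fm^{2k}$. This proves the second bound in \eqref{coer}. The first is immediate.

\textbf{Step 2. The transport part.} The operator $[D,L]$ has principal symbol $-2\bV(\xi,\xi)$, and $Dh=-(r-2)h$. Hence $[D,K_1],[D,K_2]\in\mc K^0$ have principal symbol $k\fm^{k-1}\dot\fm$, where
\[
\dot\fm=(D\bar c^2)|\xi|^2-2\gamma^2\bV(\xi,\xi)-2h^2|\xi|^2\big(2\bV(\xi,\xi)+(r-2)|\xi|^2\big).
\]
We can write $-\dot\fm-4\kappa\fm=2A_0(\xi,\xi)+2h^2|\xi|^2A_1(\xi,\xi)$, with
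\[
A_0=\bar c^2(\bV-D\log\bar c-2\kappa)+\eps_0^2(\bV-2\kappa),\qquad A_1=2\bV+r-2-2\kappa .
\]
By Lemma \ref{lem:coef}(d), $A_1\ge0$ and the first term of $A_0$ is at least $2\kappa\bar c^2$. Where $\lambda$ is large we have $\bV\ge\frac12\ge2\kappa$, and elsewhere $\bar c\gtrsim1$. So $A_0\ge0$ for small $\eps_0$. Thus $\dot\fm\preceq-4\kappa\fm$, and
\[
\langle[D,\bK]f,\bK f\rangle_E\le-4\kappa k\|\bK f\|_E^2+\text{negligible terms}.
\]

\textbf{Step 3. The wave part.} Let $Z=\nabla\log\bar\rho\cdot\nabla$. The identities $K_1Q=QK_2$ and $K_2L=LK_1$ give
\[
[\mc P-D,\bK]f=\big(\eps_0^2(K_1-K_2)w-h^2(ZK_2-K_1Z)w,\ (ZK_1-K_2Z)\phi\big).
\]
The two operators containing $Z$ are in $\mc K^{-2}$. In the energy, $\bar c(ZK_1-K_2Z)\phi$ is controlled by \eqref{lower}, and the other terms containing $Z$ have a spare factor $h$. Their contributions are negligible.

Since $QL-LQ=2\nabla\bar c^2\cdot\nabla+\Delta\bar c^2$, we have $\nabla(K_1-K_2)\in\mc K^{1-2r}$. The principal symbol of $\int\bar\rho|\eps_0^2\nabla(K_1-K_2)w|^2$ is
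\[
4k^2\bar\rho\,\eps_0^4(\nabla\bar c^2\cdot\xi)^2|\xi|^2\fm^{2k-2}\preceq Ck^2\eps_0^2\,\bar\rho\bar c^2\fm^{2k}.
\]
Here we used $|\nabla\bar c^2|\les\bar c^2$, $\eps_0\bar c\le\gamma^2$ and $\gamma^4|\xi|^4\preceq\fm^2$, so $C$ is independent of $k$ and $\eps_0$. By Step 1 and Young's inequality, this term contributes at most $(\kappa+C\eps_0^2/\kappa)k\|\bK f\|_E^2$, up to negligible terms. Taking $C\eps_0^2\le\kappa^2$ proves \eqref{comm}.
\end{proof}

\subsection{The linearized Euler flow on a ball}

\begin{proposition}\label{prop:spec}
Let $m$ be large, depending only on the profile. Let $R$ be such that $V\cdot y/|y|>c$ for $|y|\ge R$. Then $\mc L$ generates a strongly continuous semigroup on $X_R$. Its spectrum in the closed right half-plane consists of finitely many eigenvalues. The corresponding spectral projection $\Pi$ has finite rank $N$, independent of $m$ and $R$, and its range consists of functions smooth on the closed ball. For small $\delta>0$ there is an inner product on the range of $\Pi$, with norm $|\cdot|$, such that
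\begin{equation}\label{dich}
\|e^{s\mc L}(1-\Pi)\|_{X_R\to X_R}\les e^{-2\delta s},\qquad\langle\mc L\Pi f,\Pi f\rangle\ge-\tfrac\delta2|\Pi f|^2 .
\end{equation}
\end{proposition}

\begin{proof}
The equation $\p_sf=\mc Lf$ is a symmetric hyperbolic system for $(\phi,\nabla\phi,cw)$. Its characteristic velocities lie in the ball of center $V$ and radius $c$, so all of them point outward for $|y|\ge R$. Extend $f_0\in X_R$ boundedly to a compactly supported pair, solve on $\R^d$, and restrict. The result does not depend on the extension. This defines the semigroup, and also justifies Duhamel's formula on the ball.

The proofs of Lemma \ref{lem:energy} and Proposition \ref{prop:comm} apply on $\R^d$ with $h=0$, $\lambda=\langle y\rangle$, $\bar c=c$ and $\bar U=U$. In that case $\mc P=\p_s-\mc L$. For $k=m$ large they give $\frac d{ds}\|\bK f\|_E^2\le-2\|\bK f\|_E^2+C\|f\|_\low^2$. By \eqref{coer} and well-posedness with one derivative less,
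\[
\|e^{s\mc L}f_0\|_{X_R}\le Ce^{-s}\|f_0\|_{X_R}+C_s\|f_0\|_{H^{2m}\times H^{2m-1}} .
\]
The last norm is compact relative to $X_R$. So the measure of non-compactness of $e^{s\mc L}$ is $O(e^{-s})$, and the essential growth bound is at most $-1$. In each half-plane strictly to the right of that bound, the spectrum consists of finitely many eigenvalues of finite multiplicity, and it determines the growth of the semigroup \cite[Theorem V.3.1]{EN}. This gives the first bound in \eqref{dich}. The second follows from the Jordan form.

Increasing $m$ gives a dense invariant subspace, on which the spectral projections agree. Since they have finite rank, their ranges coincide. This proves smoothness and independence of $m$. For $R'>R$, the restriction $X_{R'}\to X_R$ is onto and intertwines the semigroups. Its kernel is annihilated by $e^{s\mc L}$ for large $s$, since all characteristics leave $R\le|y|\le R'$ in bounded time. Hence it is an isomorphism between the ranges of $\Pi$.
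\end{proof}

\section{Nonlinear stability}\label{sec:nl}

\subsection{Choice of parameters}

We fix $\eps_0$ and $m>d$ as in Section \ref{sec:lin}. The other parameters are chosen in the order
\[
\frac1m\gg\frac1k\gg\frac1{R_0}\gg\delta\gg\vartheta\gg\eps\gg\frac1{s_0},\qquad\text{with }\delta\le\frac\sigma2\text{ and }e^{-\sigma s_0}\le\eps^2 .
\]
Implicit constants may depend on $k$, but never on $\vartheta$, $\eps$, $s_0$ or $s_1$ below. Put $X=X_{R_0}$ and $\|f\|=\|f\|_k+\|f\|_{k+1}$. We consider solutions of \eqref{pert} on $[s_0,s_1]$ that satisfy the bootstrap assumption
\begin{equation}\label{boot}
\|f(s)\|+\|\hat f(s)\|_{L^\infty}\le\vartheta .
\end{equation}
We treat two cases together.
\begin{enumerate}
\item[(I)] $f_1$ is such a solution, $f_2=0$, $n\in\{k,k+1\}$ and $\iota=1$.
\item[(II)] $f_1$ and $f_2$ are such solutions, $n=k$ and $\iota=0$.
\end{enumerate}
In both cases $g=f_1-f_2$ solves
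\begin{equation}\label{geq}
\mc Pg=\mc N(f_1)-\mc N(f_2)+\iota\mc E .
\end{equation}
For a function $A(s)$ we write $A^\sharp=\sup_{s_0\le s\le s_1}e^{\delta(s-s_0)}A(s)$.

\begin{proposition}\label{prop:boot}
In both cases, $\|g\|_n^\sharp\les\|g(s_0)\|_n+|\Pi g|^\sharp+\iota e^{-\sigma s_0}$.
\end{proposition}

The proof takes up the next three subsections. By approximation of the data, we may compute with smooth solutions.

\subsection{Closing the low derivative bounds}

For $j\le2$ and $k$ large we have
\begin{equation}\label{interp}
\sup_B\lambda_B^{-j-2\sigma}\|\hat g\|_{C^j(B)}+\Big(\sum_B\lambda_B^{-2j-4\sigma}\|\hat g\|_{H^j(B)}^2\Big)^{1/2}\les\|g\|_n .
\end{equation}
Indeed, $\|\hat g\|_{C^0(B)}\les\lambda_B^\sigma\|g\|_n$, and $\|\hat g\|_{C^{2n-d}(B)}\les\lambda_B^{2n-\beta}\|g\|_n$ by \eqref{local}. Interpolation gives an exponent at most $\sigma+j\frac{2n-\beta}{2n-d}\le j+2\sigma$. The second bound follows in the same way, by interpolation between $L^2(B)$ and $H^{2n}(B)$.

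\begin{lemma}\label{lem:low}
We have $\|\bD\hat g\|_{L^\infty}\les\|g\|_n+\iota e^{-\sigma s}$. Moreover, with an implicit constant independent of $R_0$ and $\delta$,
\[
\|g\|_\low^\sharp\les\|g(s_0)\|_\low+R_0^{-\sigma}\|g\|_n^\sharp+C_{R_0}\|g\|_X^\sharp+\iota e^{-\sigma s_0}.
\]
\end{lemma}

\begin{proof}
Write $\bD\hat g=\mc F+\iota\hat{\mc E}$, and note that $\bD\hat\phi=\lambda^{r-2}(\bD+r-2)\phi-(r-2)\lambda^{-2}\hat\phi$. By Lemma \ref{lem:coef}, each remaining term of \eqref{geq} carries a factor $\lambda_B^{-r}$ when it is written for $\hat g$ on the rescaled ball. Since the $\hat f_i$ are bounded, for $q\in\{2,\infty\}$ we get
\[
\|\mc F\|_{L^q(B)}\les\lambda_B^{-2}\|\hat g\|_{L^q(B)}+\lambda_B^{-r}\Big(\|\hat g\|_{W^{2,q}(B)}+\max_i\|\hat f_i\|_{C^1(B)}\|\hat g\|_{W^{1,q}(B)}\Big).
\]
We have $2-r+4\sigma\le-\sigma$, so \eqref{interp} yields
\begin{equation}\label{gain}
\|\lambda^\sigma\mc F\|_{L^\infty}+\|\lambda^{\sigma-d/2}\mc F\|_{L^2}\les\|g\|_n .
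\end{equation}
This proves the first claim. For $\alpha=\sigma$ and $\alpha=\sigma+d/2$ we have
\[
(\bD+\alpha)(\lambda^{-\alpha}\hat g)=\lambda^{-\alpha}\big(\mc F+\alpha\lambda^{-2}\hat g+\iota\hat{\mc E}\big).
\]
On $|y|<R_0$ we use $|\mc F|+|\hat g|\le C_{R_0}\|g\|_X$, and elsewhere we use \eqref{gain}. The volume form grows like $e^{ds}$, so
\[
\|g(s)\|_\low\les e^{-\sigma(s-s_0)}\|g(s_0)\|_\low+\int_{s_0}^se^{-\sigma(s-s')}\big(R_0^{-\sigma}\|g\|_n+C_{R_0}\|g\|_X+\iota e^{-\sigma s'}\big)\,ds' .
\]
Since $\delta\le\sigma/2$, the second claim follows.
\end{proof}

\subsection{Closing the high derivative bounds}

\begin{lemma}\label{lem:high}
With a constant independent of $R_0$ and $\delta$, we have $\|g\|_n^\sharp\les\|g(s_0)\|_n+\|g\|_\low^\sharp+\iota e^{-\sigma s_0}$.
\end{lemma}

\begin{proof}
We use $\bK$ with exponent $n$, and Lemma \ref{lem:energy} with
\[
\rho_1=\bar\rho e^{2\chi w_1},\qquad c_1^2=\bar c^2e^{(p-1)w_1},\qquad U_1=\bar U+2\nabla(\chi\phi_1).
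\]
By \eqref{interp} and the first claim of Lemma \ref{lem:low}, the quantities that determine $C_0$ differ from their values for $f_1=0$ by $O_k(\vartheta+e^{-\sigma s})$. So $C_0$ is independent of $k$. The weights of $E_1$ and $E$ differ by factors $1+O(\vartheta)$.

The operator $\mc B=\mc P-\mc P_1$ is
\[
\mc B(\Phi,W)=\mc J\big(-2h\nabla(\chi z_1)\cdot\nabla(W+i\Phi/h)+h^{-1}(c_1^2-\bar c^2)W\big),
\]
and \eqref{geq} gives
\begin{equation}\label{Kg}
\mc P_1\bK g=[\mc P,\bK]g+\mc R+\iota\bK\mc E,\qquad\mc R=\bK\big(\mc N(f_1)-\mc N(f_2)\big)-\mc B\bK g .
\end{equation}

We estimate $\mc R$ on a rescaled ball $B$. There $\bK$ is a sum of terms $h^{2i}\lambda_B^{-j}P$, with $j=2n+2i$ and $0\le i\le n$. Each $P$ is a diagonal operator of order $j$, with uniformly smooth coefficients and scalar principal part. Put $\Lambda_B=\|\hat f_1\|_{C^2(B)}+\|\hat f_2\|_{C^2(B)}$. We claim that
\begin{equation}\label{tame}
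\big|P(\mc N(f_1)-\mc N(f_2))-\mc BPg\big|_{0,B}\les\lambda_B^{-r}\big(\Lambda_B|g|_{j,B}+\|\hat g\|_{C^1(B)}|f_2|_{j+1,B}\big)+e^{-rs}|g|_{j,B}.
\end{equation}
We use Moser's product and composition estimates \cite[Chapter 13, \S3]{Tay}. For $l\in\{0,1\}$ and scalar $P$ they give, by the Leibniz rule,
\begin{align}
\|P(FF')-FPF'\|_{H^l}&\les\|F\|_{C^1}\|F'\|_{H^{j+l-1}}+\|F\|_{H^{j+l}}\|F'\|_{C^0},\label{mos1}\\
\|P(FF')-FPF'-F'PF\|_{H^l}&\les\|F\|_{C^1}\|F'\|_{H^{j+l-1}}+\|F\|_{H^{j+l-1}}\|F'\|_{C^1}.\label{mos2}
\end{align}
Both remain true if the different occurrences of $P$ have different lower order terms. There are three parts of $\mc N$ to consider.

\emph{The quadratic part.} With $\zeta=z_1-z_2$,
\[
\mc Q(z_1)-\mc Q(z_2)=2\nabla(\chi z_2)\cdot\nabla\zeta+2\zeta\nabla\chi\cdot\nabla z_2+\mc Q(\zeta).
\]
Apply \eqref{mos1} to the first term, the product estimate to the second, and \eqref{mos2} to the third. The terms with $j+1$ derivatives on $\zeta$ add up to $2\nabla(\chi z_1)\cdot\nabla P\zeta$, and they are cancelled by $\mc BPg$.

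To bound the rest, note which products occur, apart from the common factor $\lambda_B^{-r}$. The $\hat\phi$-equation contains products of type $(\hat\phi,\hat\phi)$ and $h_B^2(w,w)$, to be measured in $H^1$. The $w$-equation contains products of type $(\hat\phi,w)$, to be measured in $L^2$ and, with a factor $h_B$, in $H^1$. So whenever $l=1$, either only $\hat\phi$ occurs or a factor $h_B$ is present. The norms of order $j+l$ of $g$ are therefore bounded by $|g|_{j,B}$, and those of order $j+l+1$ of $f_2$ by $|f_2|_{j+1,B}$. The former are multiplied by $O(\Lambda_B)$ and the latter by $O(\|\hat g\|_{C^1})$, as required.

\emph{The pressure.} With $w=w_1-w_2$, the difference of the terms $\mathsf e(w_i)-w_i$ is
\[
(e^{(p-1)w_2}-1)\,\mathsf e(w)+\mathsf e(w)-w .
\]
By \eqref{mos1} and the chain rule, $P$ of this equals $(e^{(p-1)w_1}-1)Pw$ up to an error of size $O(\Lambda_B\|w\|_{H^j}+\|w\|_{C^0}\|w_2\|_{H^{j+1}})$ in $H^1$. Commuting $P$ with the smooth coefficient $\lambda^{2r-2}\bar c^2$ gives an error of the same size. The main term is cancelled by $\mc BPg$.

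\emph{The term $G$.} It is supported where $h_B\approx1$, so $z$ and $\hat f$ have comparable norms there. By Lemma \ref{lem:coef}(b) it contributes $O\big(e^{-rs}(|g|_{j,B}+\|\hat g\|_{C^0}|f_2|_{j,B})\big)$. This proves \eqref{tame}.

By \eqref{interp}, $\lambda_B^{-r}\Lambda_B\les\vartheta$ and $\lambda_B^{-r}\|\hat g\|_{C^1(B)}\les\lambda_B^{-1}\|g\|_n$. Summing \eqref{tame} by means of \eqref{local}, we obtain
\[
\|\mc R\|_E\les\Big(\vartheta+e^{-rs}+\sum_{i=0}^nh^{2i}[f_2]_{2n+2i+1}\Big)\|g\|_n\les(\vartheta+e^{-rs})\|g\|_n .
\]
The sum vanishes in case (I). In case (II) it is $O(\|f_2\|)$, because $[f_2]_{j+1}^2\les[f_2]_j[f_2]_{j+2}$.

Now insert \eqref{Kg} in Lemma \ref{lem:energy}, and use \eqref{comm} and Lemma \ref{lem:coef}(c). For every $\eta>0$, the energy $\mathsf E=\|\bK g\|_{E_1}^2$ satisfies
\[
\mathsf E'\le(C_0-2\kappa n)\mathsf E+\big(\eta+C_k(\vartheta+e^{-\sigma s})\big)\|g\|_n^2+C_{k,\eta}\big(\|g\|_\low^2+\iota e^{-2\sigma s}\big).
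\]
Take $2\kappa k\ge C_0+3$, and then $\eta$ small. By \eqref{coer}, $\mathsf E'\le-2\mathsf E+C_k(\|g\|_\low^2+\iota e^{-2\sigma s})$. Gronwall's lemma and \eqref{coer} finish the proof.
\end{proof}

\subsection{Bounds in the space $X$}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
For $R_0$ large, Lemmas \ref{lem:low} and \ref{lem:high} give
\begin{equation}\label{toX}
\|g\|_n^\sharp\les\|g(s_0)\|_n+\|g\|_X^\sharp+\iota e^{-\sigma s_0}.
\end{equation}
We fix $R_0$, and then $\delta$ as in \eqref{dich}. From here on constants may depend on both. On $|y|<R_0$ we treat the terms with $h^2$, the deviation of the metric, $\mc N$ and $\mc E$ as a forcing. Since $k\ge m+2$,
\begin{equation}\label{forced}
\p_sg=\mc Lg+\mc G,\qquad\|\mc G\|_X\les\big(\|f_1\|+\|f_2\|+e^{-\sigma s}\big)\|g\|_n+\iota e^{-\sigma s}.
\end{equation}
Duhamel's formula and \eqref{dich} give
\[
\|(1-\Pi)g\|_X^\sharp\les\|g(s_0)\|_n+(\vartheta+e^{-\sigma s_0})\|g\|_n^\sharp+\iota e^{-\sigma s_0}.
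\]
We insert this in \eqref{toX} and absorb the small term.
\end{proof}

\subsection{Topological argument for the unstable modes}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\mc H=H^{4k+5}(M;\R^2)$, with the norm $\|f\|+\|\hat f\|_{L^\infty}$ at $s=s_0$. Fix a linear extension operator $\mc I$ from the range of $\Pi$ to $C_c^\infty(\{|y|<2R_0\})$. Consider the data
\[
f(s_0)=f'+\mc Ie,\qquad\Pi f'=0,\quad\|f'\|_{\mc H}<\eps^2,\qquad e\in\operatorname{ran}\Pi,\quad|e|\le\eps .
\]
Say that the solution is \emph{trapped} as long as $|\Pi f(s)|\le\eps e^{-\delta(s-s_0)}$. While it is trapped and \eqref{boot} holds, Proposition \ref{prop:boot} and the first claim of Lemma \ref{lem:low} give
\begin{equation}\label{trapped}
\|f(s)\|\les\eps e^{-\delta(s-s_0)},\qquad\|\hat f(s)\|_{L^\infty}\les\eps .
\end{equation}
This improves \eqref{boot}. So the solution exists and satisfies \eqref{trapped} for as long as it is trapped.

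\emph{Existence.} By \eqref{forced}, a trapped solution has $\|\mc G\|_X\les\eps^2e^{-\delta(s-s_0)}$. At a time when $e^{\delta(s-s_0)}|\Pi f|=\eps$, \eqref{dich} gives
\[
\frac d{ds}\big(e^{2\delta(s-s_0)}|\Pi f|^2\big)\ge\delta\eps^2-C\eps^3>0 .
\]
Thus the exit time is continuous in $e$ where it is finite, and it equals $s_0$ when $|e|=\eps$. If it were finite for all $e$, the value of $e^{\delta(s-s_0)}\Pi f$ at that time would retract the ball $|e|\le\eps$ onto its boundary. Hence, for each $f'$, some $e$ with $|e|<\eps$ gives a solution that is trapped forever.

\emph{Uniqueness and Lipschitz dependence.} Let $f_1,f_2$ be trapped forever. By \eqref{dich} and \eqref{forced},
\begin{equation}\label{back}
\Pi g(s)=-\int_s^\infty e^{(s-s')\mc L}\,\Pi\mc G(s')\,ds' .
\end{equation}
So $|\Pi g|^\sharp\les\eps\|g\|_k^\sharp$, with $s_1=\infty$. Case (II) of Proposition \ref{prop:boot} then gives $\|g\|_k^\sharp\les\|g(s_0)\|_k$. Therefore
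\[
|e_1-e_2|\les\eps\big(\|f_1'-f_2'\|_{\mc H}+|e_1-e_2|\big).
\]
It follows that $e=\Theta(f')$ is unique and that $\Theta$ is Lipschitz.

\emph{Conclusion.} Let $\mc O$ be the image of $\{\|f'\|_{\mc H}<\eps^2,\ |e|<\eps\}$ under \eqref{chart} at $t=0$, and let $\mc M$ be the image of the graph of $\Theta$. Then $\mc O$ is open, and $\mc M$ is a Lipschitz submanifold of codimension $N$.

Property (i) follows from \eqref{trapped}. Property (ii) holds because $(1-\mc I\Pi)C_c^\infty$ is dense in $\ker\Pi$, $\Theta$ is continuous, and \eqref{chart} preserves $C_c^\infty$. The datum with $f'=0$ equals $v_*$ outside $|x|\le2\varrho$.

On $\mc M$, formula \eqref{back} in case (I) gives $|\Pi f|^\sharp\les\eps^2$, and so $\|f\|_X^\sharp\les\eps^2$ by Proposition \ref{prop:boot}. On $\mc O\setminus\mc M$ we have $e^{\delta(s-s_0)}\|f\|_X\gtrsim\eps$ at the exit time. This proves (iii) with $\eps_1=\eps^{3/2}$.
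\end{proof}

\section{Appendix}

Apart from the profile and its parameters, the notation of this section is independent of the previous ones. Let $R=|y|$, let a prime on a function of $R$ denote $d/d\xi$ with $\xi=\log R$, and set
\[
u=\frac{V\cdot y}{R^2},\qquad S=\frac{c^2}{R^2},\qquad\theta=\frac{c'}c,\qquad\Delta=u^2-S,\qquad b=r-1,\qquad n=d-1,\qquad\mu=d-\ell b .
\]
With $f(u)=(1-u)(b+u)$, the equations \eqref{prof} become
\begin{equation}\label{ode}
S'=2S(\theta-1),\qquad u'=\mu-du-\ell u\theta,\qquad uu'+\ell S\theta=f(u).
\end{equation}
They imply
\begin{equation}\label{ode2}
\ell\theta\Delta=q(u):=u(\mu-du)-f(u)=-nu^2+(n+b-\ell b)u-b,\qquad\Delta u'=uf-(\mu-du)S .
\end{equation}
A point with $\Delta=0$ is called sonic. Following the numbering of \cite{MRRS1}, let $u_3\le u_2$ be the roots of $q$, and put
\[
u_e=\frac\mu d,\qquad u_5=\frac\mu{d+\ell},\qquad S_5=\frac{f(u_5)}\ell=\frac{dr^2}{(d+\ell)^2},\qquad P_2=(u_2,u_2^2),\qquad P_5=(u_5,S_5).
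\]
We note that
\begin{equation}\label{q5}
q(u_5)=\frac{\ell(\mu+\sqrt d\,r)(\ell+\sqrt d)}{(d+\ell)^2}\,(r^*-r).
\end{equation}

\subsection{Monotonicity of the Mach number}

\begin{proposition}\label{prop:mach}
Let $0<\ell\le2$. Every profile of speed $r>2$ has exactly one sonic radius, satisfies \eqref{expand}, and has $r<r^*$.
\end{proposition}

\begin{proof}
We have $\div(c^\ell V)=\mu c^\ell$, and $V\sim y$ at infinity. Hence $\mu>0$ and $u>0$. Put
\[
P=u'/u,\qquad X=1-\theta,\qquad Y=P+X,\qquad B=u^2+\ell S,\qquad e=d+\ell-\mu/u .
\]
Thus $Y$ is the logarithmic derivative of the Mach number $|V|/c$, and $e$ has the sign of $u-u_5$. The first matrix in \eqref{expand} has radial eigenvalue $uY$ and angular eigenvalue $uX$. From \eqref{ode},
\begin{equation}\label{XY}
\ell X=P+e,\qquad(1+\ell)X=Y+e,\qquad u^2Y=b-(b-1)u-B\theta .
\end{equation}
As $\xi\to-\infty$, $(u,X,Y,\Delta)\to(u_e,1,1,-\infty)$. As $\xi\to\infty$, $(u,X,Y,\Delta)\to(1,r,r,1)$. The main task is to show that $u>u_5$ and $Y>0$ everywhere, which also gives $X>0$. The orbit contains no non-sonic point with $P=X=0$, since such a point is an equilibrium of a regular system.

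\textbf{Step 1. The parameters.} Let $\xi_1$ be the first sonic point. At $u=1$ we have $\Delta u'=\ell bS>0$, so $u<1$ on $(-\infty,\xi_1)$. Since $q(u(\xi_1))=0$ and $q(0),q(1)<0$, both roots of $q$ lie in $(0,1)$. They satisfy $u_2u_3=b/n$ and $(1-u_2)(1-u_3)=\ell b/n$. By Cauchy--Schwarz,
\begin{equation}\label{nb}
n\ge b(1+\sqrt\ell)^2 .
\end{equation}
In particular $u_3\le(1+\sqrt\ell)^{-1}$. Also, by \eqref{nb} and $b>1$,
\[
(1+\sqrt\ell)\mu-(d+\ell)=\sqrt\ell\,\big(d-\sqrt\ell(1+\sqrt\ell)b-\sqrt\ell\big)>0 .
\]
So $u_3<u_5<u_e$. As $q(u_e)=-f(u_e)<0$, we also have $u_2<u_e$.

\textbf{Step 2. Zeros of $Y$.} Suppose that $Y=0$ at some point. There $P=-X$ and $B'=2BP$. Differentiating the last two identities in \eqref{XY} gives
\[
-(1+\ell)\theta'=Y'+\mu P/u,\qquad u^2Y'=-(b-1)uP-2B\theta P-B\theta' .
\]
Eliminate $\theta'$, and use $\mu/u=n+(1+\ell)\theta$ and $B\theta=b-(b-1)u$. The result is
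\[
\ell\Delta Y'=-X\big(nB-(1+\ell)b\big).
\]
If $u_5<u<1$, then $X>0$. So $\theta<1<B\theta$, and $B>1$. By \eqref{nb},
\begin{equation}\label{barrier}
Y=0\ \text{ and }\ u_5<u<1\quad\Longrightarrow\quad\Delta Y'<0 .
\end{equation}
If instead $u\ge1$ and $\Delta>0$, then $-q=(nu-b)(u-1)+\ell bu\ge\ell bu$ and $B>\Delta$. Hence $-B\theta>bu$, and $Y>0$ by \eqref{XY}.

\textbf{Step 3. The interval $(-\infty,\xi_1)$.} Suppose that $u>u_5$ or $Y>0$ fails, and consider the first such point. If $u>u_5$ there, then $Y=0$, and $Y'>0$ by \eqref{barrier}, which is impossible. If $u=u_5$, then $P\le0\le Y$, and \eqref{XY} forces $P=X=0$, which is also impossible. So both inequalities hold on this interval, and $u(\xi_1)=u_2\ge u_5>u_3$.

\textbf{Step 4. Sonic points.} At a sonic point we have $u\in\{u_2,u_3\}$ and $\Delta'=2u^2Y$. Differentiating $\ell\theta\Delta=q$ gives
\begin{equation}\label{sonic}
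2\ell\theta uY=q'(u)P .
\end{equation}
Suppose that $Y\le0$. Then $\theta>0$ by \eqref{XY}.

If $u=u_3$, then $P\le0$ by \eqref{sonic}. So $X<0$ and $Y<P\le0$. Moreover
\[
\ell\theta u=\mu-du-uP\ge d(u_e-u_3)>n(u_2-u_3)=q'(u_3).
\]
This contradicts \eqref{sonic}.

If $u=u_2$, then $P\ge0$ and $X\le0$. As $e\ge0$, we get $P=X=e=0$, and so $u_2=u_5$. Near this point, $\Delta=q/(\ell\theta)$ and $\ell X-P$ are $O(|u-u_5|)$. Differentiating $\ell\theta\Delta=q$ gives
\[
\big(2\ell\theta u^2+2\theta S-uq'(u)\big)P=O(|u-u_5|),
\]
and the coefficient of $P$ is positive. By Gronwall's lemma, $u\equiv u_5$ nearby. Thus the set where $u=u_5$ and $P=X=\Delta=0$ is open and closed, which is absurd.

Hence $Y>0$ and $\Delta'>0$ at every sonic point, and $\xi_1$ is the only one. If $u_2=u_5$, then $P>0$ at $\xi_1$, contrary to Step 3. So $u_3<u_5<u_2$, and $r<r^*$ by \eqref{q5}.

\textbf{Step 5. The interval $(\xi_1,\infty)$.} At $u=u_5$ we have $\Delta u'=\ell u_5(S_5-S)$. If $u$ reached $u_5$, it would first do so with $S>S_5$ and $u'<0$. While $u<u_5$, we have $(\log(uS^{\ell/2}))'=-e>0$. So $S>S_5$ and $u'<0$ also at the next point with $u=u_5$, which exists because $u\to1$. This is a contradiction, and so $u>u_5$. By Step 2, $Y'<0$ at any zero of $Y$. Since $Y\to r$, there is no zero.

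\textbf{Step 6. The second matrix.} Its eigenvalues are $2u+b-1>0$ and $2(u+u')+b-1$. If $\theta\ge0$, then $u+u'=u(Y+\theta)>0$. If $\theta<0$, then \eqref{ode} gives $2(u+u')+b-1>1-b+2b/u$, so it suffices to show $u\le2$. Where $u\ge1$ we have $B'=2(f-\ell S)<0$. Where $u=1$ we have $S<1$, so $B<1+\ell$. Hence $u^2<1+\ell\le3$ everywhere.

All four eigenvalues have positive limits as $\xi\to\pm\infty$, so \eqref{expand} follows.
\end{proof}

\subsection{Profiles in the whole range}

The inequality $r^*>2$ is equivalent to $\ell<d-2\sqrt d$. So Proposition \ref{prop:mach} and the next statement prove Theorem \ref{th:range}.

\begin{proposition}
If $0<\ell<d-2\sqrt d$, there are profiles for a sequence of speeds increasing to $r^*$.
\end{proposition}

The phase portrait, and the use of the collision of $P_2$ and $P_5$ at $r=r^*$, come from \cite{MRRS1}. Continuing a separatrix in complex time is a standard tool for unfoldings of saddle-nodes \cite{Gl,RT}. In \cite{MRRS1,KS}, the oscillation of the analytic curve through the node is deduced from the non-vanishing of a constant. We use Jensen's formula instead.

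\begin{proof}
We let $r$ vary in $[1,r^*]$. Multiplying by $\Delta$ turns \eqref{ode}--\eqref{ode2} into the polynomial field
\begin{equation}\label{field}
\dot u=(\mu-du)(g_1(u)-S),\qquad\dot S=2S(S-g_2(u)),
\end{equation}
where
\[
g_1=\frac{uf}{\mu-du},\qquad g_2=u^2-\frac q\ell,\qquad g_1-g_2=-\frac{(d+\ell)(u-u_5)\,q}{\ell(\mu-du)}.
\]

\textbf{Step 1. The interior orbit.} For $1<r<r^*$, \eqref{q5} and $q(u_e)<0$ give $u_3<u_5<u_2<u_e$. For $r=r^*$ we have $u_3=(1+\sqrt d)^{-1}<u_5=u_2$. By \eqref{q5}, $u_2-u_5$ has a simple zero at $r^*$. Note also that $g_2'>2u$ for $u\ge u_2$.

At $P_2$ and $P_5$, the Jacobian of \eqref{field} has determinant $2S(\mu-du)(g_1'-g_2')$. At $P_2$ its trace is positive and its off-diagonal entries are negative. So for $1<r<r^*$, $P_5$ is a saddle and $P_2$ is a repelling node with ratio of eigenvalues $\nu>1$. The slow direction at $P_2$ has positive slope, and the fast one has negative slope. The slow eigenvalue has a simple zero at $r^*$.

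In the variables $u$ and $z=1/S$, the field multiplied by $-z$ is
\[
\big(\mu-du-zuf,\ 2z(1-zg_2)\big).
\]
It has a saddle at $(u_e,0)$. The unstable manifold $u=u_e-\frac{u_ef(u_e)}{d+2}z+\dots$ is analytic in $(z,r)$. Let $\Gamma_r$ be its branch in $z>0$. Along it $z'=2z(1-zg_2)/(1-zu^2)$. So $u$ and $c^2=R^2/z>0$ are analytic in $R^2$ near $R=0$.

The orbit $\Gamma_r$ enters the region $\{u_2<u<u_e,\ g_2<S<g_1\}$, where $\Delta<0$. This region is invariant for increasing $\xi$, and $u$ and $S$ decrease in it. Hence $\Gamma_r$ tends to $P_2$ along the slow direction. The same conclusion holds for $r=1$. Then $\Gamma_1$ lies on the line $u=1$, and the eigenvalues at $P_2=(1,1)$ are $2$, along that line, and $d-1>2$.

We say that $\Gamma_r$ is \emph{analytic} if it is contained in a curve that is analytic at $P_2$.

\textbf{Step 2. $\Gamma_r$ is not analytic for all $r$ near $r^*$.} We use the Poincar\'e--Dulac theorem with parameters \cite[\S\S24, 36]{Arn}. Near any $r_1\in[1,r^*)$, it gives coordinates $(x,W)$ at $P_2$, analytic also in $r$, in which the orbits solve
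\begin{equation}\label{PD}
x\frac{dW}{dx}=\nu W+\alpha(r)x^m .
\end{equation}
Here $m\ge2$ is an integer, and $\alpha\equiv0$ unless $\nu(r_1)=m$. Choose a point $(x_r,W_r)\in\Gamma_r$ that depends analytically on $r$. If $\nu\notin\mathbb N$, then $\Gamma_r$ is analytic exactly when
\[
(m-\nu)W_r=\alpha x_r^m,
\]
and in that case it lies on the curve $W=W_r(x/x_r)^m$.

Suppose that $\Gamma_r$ is analytic for all $r<r^*$ near $r^*$. The displayed condition is analytic in $r$, and $\nu$ is an integer only on a discrete subset of $[1,r^*)$. So the condition propagates down to $r=1$. It follows that the function $u(z,r)$ describing $\Gamma_r$ extends analytically to $(z,r)=(1,1)$. Hence $\omega=-\p_ru|_{r=1}$ is analytic on $[0,1]$. It solves
\[
-2z(1-z)\p_z\omega=(d-z)\omega-\ell .
\]
Its Taylor coefficients at $0$ satisfy $\omega_0=\ell/d$ and $(2j+d)\omega_j=(2j-1)\omega_{j-1}$. They are positive, and the radius of convergence is $1$. By Pringsheim's theorem $\omega$ is singular at $z=1$, a contradiction.

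\textbf{Step 3. Continuation of the separatrix.} Let $\eps=r^*-r$, now small and complex. Take linear coordinates $(x,y)$ along the slow and fast directions at $\eps=0$. The fast invariant curves of $P_2$ and $P_5$ are analytic graphs $x=X_2(y,\eps)$ and $x=X_5(y,\eps)$, which agree at $\eps=0$. The vector $(P_2-P_5)/\eps$ tends to a non-zero slow vector. So $(X_2-X_5)/\eps$ does not vanish, and we may take $\eps(x-X_2)/(X_2-X_5)$ as a new coordinate $x$.

The two curves are now $x=0$ and $x=-\eps$, so $\dot x$ is divisible by $x(x+\eps)$. The quotient is positive at the origin, by the behavior of the slow eigenvalue. Divide the field by this quotient, and translate $y$ so that the nullcline $\dot y=0$ becomes $y=0$. We obtain
\begin{equation}\label{prep}
\frac{dx}{d\tau}=x(x+\eps),\qquad\frac{dy}{d\tau}=yF(x,y,\eps)+x(x+\eps)G(x,\eps),\qquad a:=F(0,0,0)>0,
\end{equation}
with $F,G$ real analytic. Here $P_2=(0,0)$, $P_5=(-\eps,0)$ and $\nu=a/\eps+O(1)$. Along the slow direction $x$ increases with $u$, so $\Gamma_r$ arrives from $x>0$.

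Fix a small $x_0>0$ and take $|\eps|\ll x_0$. The solution with $x(0)=x_0$ is
\[
x(\tau)=\frac\eps{e^{-\eps(\tau-\tau_0)}-1},\qquad\tau_0=\frac1\eps\log\Big(1+\frac\eps{x_0}\Big)\approx\frac1{x_0}.
\]
Let $y_\Gamma(\tau)$ describe $\Gamma_r$. Then $y_\Gamma(0)=O(x_0)$ is holomorphic near $\eps=0$.

For $-\frac{5\pi}6<\arg\eps<\frac\pi3$, choose $\varphi\in[\frac\pi{12},\frac{5\pi}{12}]$ with $|\arg\eps+\varphi|<\frac{5\pi}{12}$. On the ray $\arg\tau=\varphi$ we have $|\tau-\tau_0|\gtrsim1/x_0$. Near the sector $|\arg\zeta|\le\frac{5\pi}{12}$ we have $|e^{-\zeta}-1|\gtrsim\min(1,|\zeta|)$. Hence $|x|\les x_0$ on the ray. By the contraction principle, the equation
\[
y(\tau)=-\int_\tau^{\infty e^{i\varphi}}e^{a(\tau-\tau')}\big((F-a)y+x(x+\eps)G\big)\,d\tau'
\]
has a unique solution $y_+$ with $|y_+|\le x_0$. It is the only solution of \eqref{prep} on the ray with this bound. The same contraction works for holomorphic functions on the sector between two admissible rays, so $y_+(0)$ does not depend on $\varphi$. Thus
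\[
\mc D(\eps)=y_\Gamma(0)-y_+(0)
\]
is bounded and holomorphic on a small sector of opening $7\pi/6$.

Now let $\eps>0$ and $\varphi=\pi/4$. We also have $|x|\les x_0$ on the part of the strip $0\le\Im\tau\le\pi/\eps$ to the left of the ray. Since $\Re F\ge a/2$, solving to the left extends $y_+$ there, with $|y_+|\le x_0$ and $y_+\to0$ as $\Re\tau\to-\infty$. The contraction also extends $y_+$ to the sector $(1+i)\pi/\eps+\{0\le\arg\le\pi/4\}$.

On the line $\Im\tau=\pi/\eps$, the variable $x$ is real and runs from $0$ to $-\eps$. There $y_+$ is real, by uniqueness, and it tends to $0$ at both ends. So it is a separatrix $\Sigma$ joining $P_2$ to $P_5$. For real $\tau\le0$, $y_+$ is the continuation of $\Sigma$ around $x=0$ through the upper half-plane.

\textbf{Step 4. Choice of the speeds.} For fixed $\eps>0$, a real analytic change $W=y+O(|x|+y^2)$ brings \eqref{prep} to the form \eqref{PD} near $P_2$. If $\nu\notin\mathbb N$, then for some real $C,C'$,
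\[
W_\Gamma=Cx^\nu,\qquad W_\Sigma=C'|x|^\nu,\qquad W_+=C'e^{-i\pi\nu}x^\nu .
\]
If $\nu\in\mathbb N$, then
\[
W_\Gamma=x^\nu(C+\alpha\log x),\qquad W_\Sigma=x^\nu(C'+\alpha\log|x|),\qquad W_+=x^\nu(C'+\alpha\log x-i\pi\alpha).
\]
In both cases $W_\Gamma-W_+=Zx^\nu$ for a constant $Z(\eps)$, and the formulas show that
\begin{equation}\label{crit}
e^{i\pi\nu}Z\in\R\quad\Longrightarrow\quad\Gamma_r\text{ is analytic, and }W_\Gamma-W_\Sigma=e^{i\pi\nu}Z|x|^\nu\text{ for }x<0 .
\end{equation}
Also, $Z=0$ if and only if $\mc D=0$. So $\mc D\not\equiv0$, by Step 2.

For $\tau\le0$, the difference $\tilde y=y_\Gamma-y_+$ solves $d\tilde y/d\tau=\tilde F\tilde y$, where $\tilde F$ is a divided difference of $yF$. We have $\Re\tilde F\ge a/2$. Since $x$ and $y_\Gamma$ are real, $|\Im\tilde F|\les|\tilde y|\les e^{a\tau/2}$. Therefore, where $\mc D\neq0$,
\[
\arg Z=\arg\mc D-\int_{-\infty}^0\Im\tilde F\,d\tau,
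\]
and the integral is bounded and continuous in $\eps$.

We claim that there are arbitrarily long intervals of values of $\zeta=1/\eps$, tending to infinity, on each of which $\mc D$ stays in an open half-plane with $0$ on its boundary. The function $E(\zeta)=\mc D(1/\zeta)$ is bounded and holomorphic on $\zeta_0+\{-\frac\pi3<\arg<\frac{5\pi}6\}$, for a large real $\zeta_0$. The power $(\zeta-\zeta_0)^{6/7}$ maps this sector to a half-plane. By Phragm\'en--Lindel\"of, a non-zero bounded holomorphic function on a half-plane cannot decay faster than every exponential along an interior ray. So there are real $\zeta_j\to\infty$ with $|E(\zeta_j)|\ge\exp(-C\zeta_j^{6/7})$.

Choose $|\gamma_j|=1$ with $\gamma_jE(\zeta_j)>0$. Apply Jensen's formula to $\gamma_jE(\zeta)+\overline{\gamma_jE(\bar\zeta)}$ on the disc $|\zeta-\zeta_j|<\zeta_j/2$. This function has $O(\zeta_j^{6/7})$ zeros in $|\zeta-\zeta_j|<\zeta_j/4$. Hence $\Re(\gamma_jE)$ has no zero on some real interval of length $\gtrsim\zeta_j^{1/7}$ in that disc. This proves the claim.

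On these intervals $\arg Z$ has bounded oscillation, while $\pi\nu=\pi a\zeta+O(1)$. So $e^{i\pi\nu}Z$ takes both positive and negative real values. By \eqref{crit}, there are speeds $r<r^*$, arbitrarily close to $r^*$, for which $\Gamma_r$ is analytic and its continuation past $P_2$ lies below $\Sigma$ in the $(u,S)$-plane.

\textbf{Step 5. The exterior orbit.} Fix such a speed, with $r>2$. The analytic curve has slope at least $g_2'(u_2)>2u_2$ at $P_2$. So both $\dot u$ and $\Delta$ have simple zeros along it, and the solution of \eqref{ode} crosses $P_2$ analytically at a finite $\xi$.

Past $P_2$, both $u$ and $S$ decrease, so the orbit enters $\{u_5<u<u_2,\ g_1<S<g_2\}$. This region is backward invariant. It contains $\Sigma$, because the stable direction at $P_5$ has positive slope. Our orbit can neither cross $\Sigma$ nor tend to the saddle $P_5$. So it crosses $S=g_1$ and enters
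\[
\Omega=\{u>u_5,\ 0<S<g_1(\min(u,u_2))\}.
\]
In $\Omega$ we have $\Delta>0$ and $\dot S<0$. Also $\dot u>0$ for $u\le u_2$, and $\dot u<0$ for large $u$. So $\Omega$ is forward invariant, and the orbit tends to $(1,0)$.

In the variables $(1-u,\sqrt S)$, the system in $\xi$ is analytic at the origin, with linear part $-rI$. By Poincar\'e's linearization theorem, both variables are analytic functions of $R^{-r}$ for large $R$. Since $(\log\sqrt S)'=-r+O(R^{-r})$, the product $R^r\sqrt S$ has a positive limit. This gives \eqref{decay}. Finally, set
\[
\Psi=-\frac1{r-2}\Big(\frac{y\cdot U}2+\frac{|U|^2}4+\frac{c^2}{p-1}\Big).
\]
The last equation of \eqref{ode} gives $2\nabla\Psi=U$, and so \eqref{prof} holds.
\end{proof}

\end{document}
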